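\documentclass[a4paper,11pt,twoside,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\begin{document}

\title{Stable existence of anti-self-dual instantons in dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

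\section{Introduction}

Let $M$ be a closed connected $8$-manifold with an almost $Spin(7)$-structure $\Omega$ and associated metric $g$. We do not assume that $\Omega$ is closed. The operator $\varphi \mapsto *(\Omega \wedge \varphi)$ on $2$-forms has eigenvalues $3$ and $-1$. Its eigenspaces $\Lambda_+^2$ and $\Lambda_-^2$ have dimensions $7$ and $21$, and we write $P_+$ and $P_-$ for the two projections. By an instanton we mean a smooth unitary connection $A$ such that
\begin{equation} \label{asd}
P_+ F_A = 0.
\end{equation}
On a Calabi-Yau fourfold we have $\Omega = \frac{1}{2} \, \omega^2 + \Re \theta$, where $\omega$ is the K\"ahler form and $\theta$ the normalized holomorphic volume form. In that case (\ref{asd}) is the complex anti-self-duality equation of S.~K.~Donaldson and R.~P.~Thomas \cite{DT}.

In dimension $4$, C.~H.~Taubes \cite{Ta1,Ta2} proved that instantons exist on every closed oriented Riemannian manifold once the second Chern class is large. In dimension $8$, G.~Tian \cite{Ti} showed that instantons can only concentrate along Cayley cycles. S.~Brendle \cite{Br} and T.~Walpuski \cite{Wa} carried the construction of Taubes over to this setting. Their theorems take as input a Cayley submanifold together with a solution of a balancing equation on it. Instantons on particular compact manifolds with holonomy $Spin(7)$ were found by C.~Lewis \cite{Le}, Y.~Tanaka \cite{Tan}, T.~Walpuski \cite{Wa}, and M.~Galdeano, D.~Platt, Y.~Tanaka, and L.~Wang \cite{GPTW}. All these manifolds are close to an orbifold limit. On a general manifold with holonomy $Spin(7)$, the only instantons known to us are those built from line bundles and the Levi-Civita connection.

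The purpose of this paper is to prove a general existence theorem in which the rank is allowed to be large. It requires neither a Cayley submanifold nor a non-degeneracy assumption.

There is an equivariant surjection $\Pi: \Lambda^4 \to \Lambda_+^2$, unique up to a factor, and it annihilates $\Lambda_-^2 \wedge \Lambda_-^2$. Hence a bundle $E$ which carries an instanton satisfies the following condition:
\begin{equation} \label{nec}
\begin{array}{l}
\text{$c_1(E)$ is represented by a closed section of $\Lambda_-^2$, and} \\
\text{$\ch_2(E)$ is represented by a closed section of $\ker \Pi$.}
\end{array}
\end{equation}
We call $\xi \in \Lambda_-^2$ \emph{negative} if $\xi^4 < 0$. Let $\cK \subset \ker \Pi$ be the closed convex cone generated by the forms $-\xi \wedge \xi$ with $\xi$ negative. We call a $4$-form \emph{positive} if at each point it lies in the interior of $\cK$, relative to $\ker \Pi$. The cone $\cK$ contains the volume forms of all Cayley planes, and $\Omega$ is positive.

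\begin{theorem} \label{main}
Let $\sigma$ be a smooth closed positive $4$-form with rational cohomology class, and let $E$ be a complex vector bundle satisfying (\ref{nec}). Then there exists an $SU(N)$-bundle $W$ with the following properties.

(i) $W$ carries an instanton, and $c_2(W)$ is a positive multiple of $[\sigma]$.

(ii) $W \oplus E$ carries an instanton.

In particular, the bundles which carry instantons generate exactly the subgroup of $K(M)$ defined by (\ref{nec}).
\end{theorem}

If the holonomy group is $Spin(7)$, the hypotheses can always be met.

\begin{theorem} \label{spin7}
Suppose that $\Omega$ is parallel and the holonomy group equals $Spin(7)$. Then every complex vector bundle over $M$ carries an instanton after adding a bundle which itself carries an instanton. Thus $K(M)$ is generated by bundles with irreducible instantons. Moreover, every class in $H^4(M,\Q)$ which is sufficiently close to $[\Omega]$ has a positive multiple which is the second Chern class of an $SU(N)$-instanton.
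\end{theorem}

On a Calabi-Yau fourfold, the number $\int_M c_2 \wedge \theta$ is real and non-negative for every $SU(N)$-instanton, and it vanishes only if the connection is Hermitian Yang-Mills (see \cite{DT,Le}). For this reason, existence in the case of equality has been proposed as an approach to the Hodge conjecture (see \cite{Ti,Ra}). We prove stable existence whenever the inequality is strict.

\begin{theorem} \label{cy}
Let $M$ be a Calabi-Yau fourfold with holonomy group $SU(4)$, and let $h \in H^2(M,\Q)$ be sufficiently close to $[\omega]$. Suppose that $\alpha \in H^4(M,\Q)$ satisfies $\int_M \alpha \wedge \theta > 0$. Then, for every large integer $n$, a positive multiple of $\alpha + n \, h^2$ is the second Chern class of a complex anti-self-dual $SU(N)$-instanton.
\end{theorem}

Since the phase of $\theta$ is at our disposal, this applies to every rational class with a non-zero $(4,0)$-component.

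On a small scale, our instantons are close to direct sums of line bundles with constant curvatures. If the difference of two of these curvatures is negative, then the linearized operator between the two line bundles is surjective, and its kernel contains Gaussian $1$-forms. The quadratic terms of these Gaussians are used to cancel the remaining obstructions on average.

Several of the ideas have predecessors. Donaldson cancelled an error on average by many small instantons in \cite{Do1}, and he used Gaussian sections on a small scale in \cite{Do2}. Instantons on $4$-tori were obtained formally from constant abelian curvature in \cite{GGP}. We borrow the language of infinitesimal rigidity from the theory of frameworks \cite{AR}. The estimates for large matrices rest on work of M.~B.~Hastings \cite{Ha} and \'E.~Ricard \cite{Ri}, which T.~Tran \cite{Tr} has combined in the same way.

In Section 2, we collect the algebraic properties of negative forms.

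In Section 3, we choose the curvatures of the line bundles.

In Section 4, we solve a model problem on $\R^8$, with estimates independent of the rank.

In Section 5, we construct approximate solutions on $M$.

In Section 6, we study a balancing condition which comes from the second Chern form.

In Section 7, we obtain an exact solution from Schauder's fixed point theorem. This proves Theorem \ref{main}.

In Section 8, we deduce Theorems \ref{spin7} and \ref{cy}.

\section{Negative $2$-forms}

We refer to \cite{Jo} for the linear algebra of $Spin(7)$. We identify $\Lambda^2$ with $\mathfrak{so}(8)$, so that $\Lambda_-^2 = \mathfrak{spin}(7)$. The Lie bracket gives an isomorphism $\Lambda_-^2 \cong \mathfrak{so}(\Lambda_+^2)$. Differentiating the identity $*(\alpha \wedge \alpha \wedge \Omega) = 3 \, |P_+ \alpha|^2 - |P_- \alpha|^2$ along the rotations generated by $\Lambda_+^2$, we see that $\Pi$ can be normalized by
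\begin{equation} \label{Pi}
\Pi(\alpha \wedge \beta) = [P_- \alpha,P_+ \beta] + [P_- \beta,P_+ \alpha].
\end{equation}

Let $\cN$ be the set of negative forms. For $\eta \in \cN$ there are complex coordinates $z_j = x_j + iy_j$ such that $\Omega = \frac{1}{2} \, \omega^2 + \Re (dz_1 \wedge \ldots \wedge dz_4)$ with $\omega = \sum dx_j \wedge dy_j$, and
\begin{equation} \label{normal}
\eta = \sum_{j=1}^4 \lambda_j \, dx_j \wedge dy_j, \qquad \sum_{j=1}^4 \lambda_j = 0, \qquad \lambda_2,\lambda_3,\lambda_4 > 0.
\end{equation}
In particular, $\cN$ is connected. Since $|\lambda_1|$ exceeds the other $\lambda_j$, the line $\C \, d\bar{z}_1$ is a simple eigenspace of $\eta$. Therefore
\[\omega(\eta) = 4 \, P_+(dx_1 \wedge dy_1) = \omega\]
is a well-defined smooth function of $\eta$. It is odd and equivariant, hence a submersion onto a sphere in $\Lambda_+^2$, and
\begin{equation} \label{comm}
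[\eta,\omega(\eta)] = 0.
\end{equation}
We put $\omega(0) = 0$. If $p \neq 0$ is a decomposable $2$-form, then $P_- p$ is negative. Indeed, $Spin(7)$ is transitive on oriented $2$-planes, and $-4 \, P_-(dx_1 \wedge dy_1)$ corresponds to $\lambda = (-3,1,1,1)$.

\begin{lemma} \label{cone}
The cone $\cK$ contains the volume form of every Cayley plane and spans $\ker \Pi$. The form $\Omega$ is positive.
\end{lemma}

\textbf{Proof.}
The first statement follows by letting $\lambda \to (-1,1,0,0)$. The space $\ker \Pi$ is the sum of irreducible representations of dimensions $1$, $27$, $35$. The components of a Cayley volume form have squared norms $\frac{1}{14}$, $\frac{3}{7}$, $\frac{1}{2}$. Thus $\cK$ spans $\ker \Pi$. For $\xi \in \cN$, the average of $-\xi^2$ over $Spin(7)$ is a positive multiple of $\Omega$. Hence a linear functional which is non-negative on $\cK$ and vanishes at $\Omega$ must vanish on $\cK$. \qed

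Let $Z \subset \Lambda_-^2$ be a finite set with $Z - Z \subset \cN \cup \{0\}$. A \emph{flex} of $Z$ is a map $v: Z \to \Lambda_+^2$ such that
\[\langle v(\zeta) - v(\zeta'),\omega(\zeta - \zeta') \rangle = 0\]
for all $\zeta,\zeta' \in Z$. By (\ref{comm}), the maps $v(\zeta) = v_0 + [\zeta,v_1]$ with $v_0,v_1 \in \Lambda_+^2$ are flexes. We call them trivial, and we call $Z$ \emph{rigid} if it has no other flexes. We call $Z$ \emph{full} if $Z$ spans $\Lambda_-^2$ and if, for every $\xi$ with $\xi - Z \subset \cN \cup \{0\}$, the vectors $\omega(\xi - \zeta)$, $\zeta \in Z$, span $\Lambda_+^2$.

\begin{lemma} \label{rigid}
Let $\vartheta \in \cN$ be a unit vector, let $0 < r_1 < r_2$, and let $\varepsilon > 0$. There is an odd map $h: \Lambda_-^2 \to \Lambda_-^2$ with Lipschitz constant at most $\varepsilon$, supported in $\{r_1 < |\xi| < r_2\}$, such that the image of $\{r\vartheta: r_1 < r < r_2\}$ under $\id + h$ contains a finite set which is full and rigid.
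\end{lemma}

\textbf{Proof.}
Fix a compact interval $I \subset (r_1,r_2)$ and a small $\kappa > 0$. Call a finite set $\{t_j \vartheta + y_j\}$ thin if the $t_j$ are distinct interior points of $I$, $y_j \perp \vartheta$, $|y_j| < \kappa$, and $|y_i - y_j| < \kappa \, |t_i - t_j|$ for $i \neq j$. The differences of distinct points in a thin set are negative. By piecewise linear interpolation and a cut-off, a thin set lies on the image of the segment under a map $\id + h$ of the required kind, provided $\kappa$ is small. It is therefore enough to find a thin set which is full and rigid.

Consider the tuples $(\xi,v,\zeta_1,\ldots,\zeta_{28})$ with $v \in \Lambda_+^2$, $|v| = 1$, $\xi - \zeta_j \in \cN$, and $\langle v,\omega(\xi - \zeta_j) \rangle = 0$ for all $j$. These $28$ equations are independent, while $(\xi,v)$ has $27$ degrees of freedom. Hence the tuples $(\zeta_j)$ which occur form a set of measure zero. It follows that almost every thin set with $29$ elements is full.

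Among all full thin sets, let $Z$ be one whose space of flexes has the least dimension. If $Z' \supset Z$ is thin, a flex of $Z'$ is determined by its restriction to $Z$. By minimality, every flex $v$ of $Z$ extends uniquely to $Z'$. Let $O$ be a small ball around the midpoint of two consecutive points of $Z$. For $\xi \in O$, the set $Z \cup \{\xi\}$ is thin, and this defines $v(\xi)$. The function $v$ is smooth on $O$, since it solves an injective linear system with smooth coefficients. If $\eta$ is close to $\vartheta$ and $t$ is small, then $Z \cup \{\xi,\xi + t\eta\}$ is thin as well. Letting $t \to 0$, we find that $T = dv_\xi$ satisfies
\[\langle T\eta,\omega(\eta) \rangle = 0\]
for all $\eta$ near $\vartheta$.

The pairs $(\eta,\omega)$ with $|\omega| = 2$ and $[\eta,\omega] = 0$ form a connected analytic manifold of dimension $21$. Hence $\langle T\eta,\omega \rangle = 0$ for all these pairs. Identifying $\Lambda_-^2$ with $\Lambda^2(\Lambda_+^2)$, we conclude that $T(a \wedge b)$ lies in the span of $a$ and $b$. For fixed $a$, the map $b \mapsto T(a \wedge b)$ is thus a scalar $l(a)$ modulo $a$, and $l$ is linear. This gives $T(a \wedge b) = l(a) \, b - l(b) \, a$. In other words, $dv_\xi(\eta) = [\eta,v_1(\xi)]$ for a smooth function $v_1$. The symmetry of second derivatives yields
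\[[\eta,\partial_{\eta'} v_1] = [\eta',\partial_\eta v_1].\]
If $\eta = a \wedge b$ and $\eta' = c \wedge d$ with $a,b,c,d$ independent, both sides must vanish. Varying $c$ and $d$, we obtain $\partial_\eta v_1 = 0$. So $v_1$ is constant, and after subtracting a trivial flex we have $v = 0$ on $O$. Then $\langle v(\zeta),\omega(\xi - \zeta) \rangle = 0$ for all $\zeta \in Z$ and $\xi \in O$. Since $\omega$ is a submersion, $v$ vanishes on $Z$. \qed

\section{Choice of the curvatures}

\begin{proposition} \label{design}
Let $\sigma$ be a positive $4$-form. After multiplying $\sigma$ by a positive rational number, we can find a compact set $\cS \subset \Lambda_-^2 T^*M$, continuous sections $\zeta_1,\ldots,\zeta_s$ of $\cS$, and a closed invariant cone $\Gamma \subset \cN \cup \{0\}$ such that the following holds at each $x \in M$.

(i) The fibre $\cS_x$ is connected, $0 \in \cS_x = -\cS_x$, and $\cS_x - \cS_x \subset \Gamma$.

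(ii) The sections occur in pairs $\pm \zeta$, they span $\Lambda_-^2$, and $\sigma = -\frac{1}{s} \sum \zeta_i^2$.

(iii) For each $\xi \in \cS_x$, the vectors $\omega(\xi - \zeta_i)$ span $\Lambda_+^2$.

(iv) If $\langle v_i - v_j,\omega(\zeta_i - \zeta_j) \rangle = 0$ for all $i,j$, then $v_i = v + [\zeta_i,v']$ for some $v,v' \in \Lambda_+^2$.
\end{proposition}

\textbf{Proof.}
\emph{Step 1.} Let $U_0$ be a closed ball, let $e_1,e_2$ be independent $1$-forms near $U_0$, and put $p_0 = e_1 \wedge e_2$. Let $e$ be a $1$-form which has no zeros outside the interior of $U_0$. Each point outside this interior has a compact neighborhood on which some form $e \wedge e'$ does not vanish. We may arrange that $e' \in \{e_1,e_2\}$ whenever the neighborhood meets $U_0$. We obtain finitely many compact sets $U_\alpha$ whose interiors cover $M$, and nowhere vanishing forms $p_\alpha$ on $U_\alpha$ with $p_\alpha \wedge p_\beta = 0$ for all $\alpha,\beta$. At each point, every linear combination of the $p_\alpha$ is decomposable. So the unit vectors $\eta_\alpha = P_- p_\alpha / |P_- p_\alpha|$ have the following property:
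\begin{equation} \label{span}
\text{their span at each point lies in a fixed closed cone in $\cN \cup \{0\}$.}
\end{equation}

\emph{Step 2.} Fix a point $x_0$ in the interior of some $U_\beta$. Near $x_0$ we use a $Spin(7)$-frame in which $\eta_\beta$ is constant. Choose finitely many constant unit vectors $\vartheta_l \in \cN$ such that, near $x_0$, the form $\sigma$ is interior to the cone generated by the $-\vartheta_l^2$. We define a homotopy of the family $(\eta_\alpha)$ near $x_0$. First move each $\eta_\alpha$ along a great circle to $\eta_\beta$ or $-\eta_\beta$, choosing a sign for which the two are not antipodal at $x_0$. Then move this common direction along a path in $\cN$ which passes through all the $\vartheta_l$ and afterwards rests for a while at some $\vartheta$. Finally run the homotopy backwards. Property (\ref{span}) is preserved throughout. Multiplying the parameter of the forward homotopy by a cut-off function, we get a loop of families defined on all of $M$, which agrees with the above on a ball $B$ around $x_0$.

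We cover $M$ by finitely many such balls and concatenate the loops. The result is a family $\eta_\alpha(x,t)$, $t \leq t_0$, which is Lipschitz in $t$, constant for $t \leq 0$, and satisfies (\ref{span}). Let
\[\cS = \big \{ r \, \eta_\alpha(x,\varepsilon \log |r|): x \in U_\alpha, \, |r| \leq e^{t_0/\varepsilon} \big \},\]
where $r = 0$ gives the zero section. Suppose that $|r| \geq |r'| > 0$, and put $t = \varepsilon \log |r|$, $t' = \varepsilon \log |r'|$. Then
\[|r'| \, |\eta_\beta(x,t) - \eta_\beta(x,t')| \leq C\varepsilon \, (|r| - |r'|) \leq C\varepsilon \, |r \, \eta_\alpha(x,t) - r' \, \eta_\beta(x,t)|.\]
Hence (i) holds if $\varepsilon$ is small.

\emph{Step 3.} Over each ball $B$, the set $\cS$ contains a constant positive multiple of each $\vartheta_l$, and a segment $\{r\vartheta: r_1 < r < r_2\}$. We may assume that the shells $\{r_1 < |\xi| < r_2\}$ of the different balls are disjoint and contain none of those multiples. We apply to $\cS$ the maps $\id + h$ from Lemma \ref{rigid}, with $h$ cut off outside $B$. If the Lipschitz constants are small, then (i) persists with a slightly larger cone. Over $B$, the new set $\cS$ contains a constant finite set $Z_B$ which has a full and rigid subset, and which contains a multiple of each $\vartheta_l$. Each $\zeta \in Z_B$ is the endpoint of a continuous family of paths $\gamma_\zeta(x,\cdot): [0,1] \to \cS_x$, $x \in B$, which start at $0$.

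\emph{Step 4.} On $B$ we can write $\sigma$ as a combination of all the $-\zeta^2$, $\zeta \in Z_B$, with positive continuous coefficients. A partition of unity gives
\[\sigma = -\sum_B \sum_{\zeta \in Z_B} a_\zeta \, \zeta^2,\]
where $a_\zeta \geq 0$ is supported in $B$. At each point there is some $B$ for which all $a_\zeta$, $\zeta \in Z_B$, exceed a fixed positive number. For a large integer $p$, let $\zeta_1,\ldots,\zeta_s$ be the sections
\[\pm \gamma_\zeta \big ( x,\min \{1,\max \{0,p \, a_\zeta(x) - j\}\} \big ), \qquad j \in \Z, \quad 0 \leq j \leq p \, \max a_\zeta,\]
extended by zero. At each point their values include one of the sets $Z_B$. As $p \to \infty$, the tensor $Q_p = \frac{1}{2p} \sum \zeta_i \otimes \zeta_i$ converges uniformly to the positive definite tensor $Q = \sum a_\zeta \, \zeta \otimes \zeta$. We apply the linear map $Q^{1/2} Q_p^{-1/2}$ to $\cS$ and to the $\zeta_i$. Then $\sum \zeta_i^2 = -2p \, \sigma$, which gives (ii).

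This linear map tends to the identity. By compactness, for large $p$ it preserves (i), the rigidity of the chosen subset of $Z_B$, and the fact that this subset alone satisfies (iii). This proves (iii). In (iv), we subtract a trivial flex so that $v_i = 0$ on that subset. Then all $v_i$ vanish by the spanning property. \qed

We fix these data for the rest of the proof. Let $\psi$ be an even, invariant, smooth function with compact support in $\cN$, and put
\[w(\eta) = \psi(\eta)^2 \, \omega(\eta), \qquad \phi_x(\xi) = \sum_{j=1}^s w(\xi - \zeta_j(x)).\]
Both functions are odd. By compactness we can choose $\psi$ so that (iii) and (iv) hold with $w$ in place of $\omega$, with uniform bounds. It follows from (\ref{comm}) that
\begin{equation} \label{equil}
\sum_i \phi(\zeta_i) = 0, \qquad \sum_i [\zeta_i,\phi(\zeta_i)] = 0.
\end{equation}

\section{The model problem on $\R^8$}

We identify some tangent space $T_{x_0} M$ with $\R^8$ by a $Spin(7)$-frame. A \emph{model} is a diagonal $N \times N$ matrix $\Xi$ with entries $\xi_1,\ldots,\xi_N \in \cS_{x_0}$, together with a splitting into coordinate subspaces
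\[\C^N = V_0 \oplus V_1 \oplus \ldots \oplus V_s\]
such that $\dim V_j = n$ and $\Xi = \zeta_j(x_0)$ on $V_j$ for $j \geq 1$. It determines the connection
\[A_\Xi = -\tfrac{i}{2} \, \Xi(x,\cdot), \qquad iF_{A_\Xi} = \Xi.\]

Matrices are measured in the operator norm, and $\tr$ denotes the trace divided by the rank. Constants $C$ are independent of the model, and in particular of $N$. We fix $\gamma = \frac{1}{100}$. H\"older norms are computed on unit balls in a radial gauge. Schauder estimates hold uniformly in $N$, as one sees by applying the scalar estimates to matrix coefficients and absorbing the lower order terms.

Let $\Xi_1,\ldots,\Xi_{21}$ be the components of $\Xi$. By a \emph{commutator of size $K$} we mean an expression $\sum_a (\Xi_a M_a - M_a \Xi_a)$ with $|M_a| \leq K$.

\begin{lemma} \label{schur}
For a smooth function $h$, the norm of the map $(X_{kl}) \mapsto (h(\xi_k,\xi_l) \, X_{kl})$ is bounded in terms of finitely many derivatives of $h$ on a fixed ball. If $h$ vanishes on the diagonal, the image of $X$ is a commutator whose size obeys the same bound. For a Schwartz function $h$ and $t > 0$, the norm of $(X_{kl}) \mapsto (h(t(\xi_k - \xi_l)) \, X_{kl})$ is at most $C \, \|\hat{h}\|_{L^1}$.
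\end{lemma}

\textbf{Proof.}
If $h$ is a character, the map multiplies $X$ on both sides by unitary matrices. The bounds follow by Fourier inversion. If $h$ vanishes on the diagonal, write $h(\xi,\xi') = \sum_a (\xi - \xi')_a \, h_a(\xi,\xi')$. \qed

\begin{lemma} \label{expander}
For every $n$ there are $U_1,\ldots,U_4 \in U(n)$ such that every traceless Hermitian matrix $h$ can be written as
\[h = \sum_{l=1}^4 (X_l - U_l X_l U_l^*), \qquad |X_l| \leq C \, |h|.\]
The $X_l$ are Hermitian and depend continuously on $h$, and $C$ is independent of $n$.
\end{lemma}

\textbf{Proof.}
We write $\|\cdot\|_p$ for the Schatten norms. By \cite{Ha}, we can choose the $U_l$ so that $\|X\|_2 \leq C \sum \|X - U_l^* X U_l\|_2$ for traceless $X$. (For the finitely many small $n$, any irreducible tuple will do.) We claim that
\[\inf_{t \in \R} \|\chi - t\|_1 \leq C \sum_l \|\chi - U_l^* \chi U_l\|_1\]
for Hermitian $\chi$; compare \cite{Tr}. We may assume that the infimum equals $1$ and is attained at $t = 0$. Let $\varepsilon$ denote the sum on the right. By \cite{Ri}, the map $\chi \mapsto \chi \, |\chi|^{-1/2}$ from the unit ball of $\|\cdot\|_1$ to that of $\|\cdot\|_2$ is H\"older continuous with exponent $\frac{1}{2}$, and its inverse is Lipschitz, with constants independent of $n$. Thus $\chi \, |\chi|^{-1/2}$ is within $C\varepsilon^{1/2}$ of a scalar in $\|\cdot\|_2$, and $\chi$ is within $C\varepsilon^{1/2}$ of a scalar in $\|\cdot\|_1$. Hence $1 \leq C\varepsilon^{1/2}$, as claimed.

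The existence of the $X_l$ follows by duality. A partition of unity on the unit sphere and homogeneous extension make the choice continuous. \qed

A $\Lambda_+^2$-valued matrix $f$ is called \emph{balanced} if
\[\tr f = 0, \qquad \Pi \tr(\Xi \wedge f) = 0.\]
Commutators are balanced. Put $w_j = w(\Xi - \zeta_j)$. For a matrix $u$ which vanishes on $V_j^\perp$, we define
\[Q_j(u) = w_j \, u \, u^* - u^* \, w_j \, u.\]
This is balanced as well, since $u \, \Xi = \zeta_j \, u$ and $\Pi((\Xi - \zeta_j) \wedge w_j) = 0$ by (\ref{Pi}) and (\ref{comm}).

\begin{proposition} \label{matrix}
There is $\varepsilon_0 > 0$ with the following property. Suppose that $\dim V_0 \leq \varepsilon_0 n$. Let $f$ be Hermitian and balanced, with $|f - \phi(\Xi)| \leq \varepsilon_0$. Then there are at most $C$ matrices $u_\nu$, with $|u_\nu| \leq C$, such that $f - \sum_\nu Q_{j_\nu}(u_\nu)$ is a commutator of size $C$. The indices $j_\nu$ are independent of $f$, and the $u_\nu$ depend continuously on $f$.
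\end{proposition}

\textbf{Proof.}
We write $\equiv$ for equality up to a commutator of size $C$. By Proposition \ref{design} (iii), there are smooth functions $w_j'$, with uniform bounds, such that $\sum_j w(\xi - \zeta_j) \, \langle w_j'(\xi),v \rangle = v$ for $\xi \in \cS_{x_0}$ and $v \in \Lambda_+^2$. Let $X_j$ be the Hermitian part of $\langle w_j'(\Xi),f - \phi(\Xi) \rangle$. Then $|X_j| \leq C\varepsilon_0$, and Lemma \ref{schur} gives
\[\sum_j w_j X_j \equiv f - \phi(\Xi).\]
Let $T$ be equal to $1$ on $V_0$ and to $\frac{1}{4}$ on $V_0^\perp$. The matrices $T_j = T + X_j$ are positive.

We identify each $V_j$, $j \geq 1$, with $\C^n$ by an isometry $J_j: \C^n \to \C^N$. We may assume that $K = \varepsilon_0^{-1}$ is an integer. Choose $K$ partial isometries from $\C^n$ onto $V_0$ with mutually orthogonal initial spaces, multiply them by $K^{-1/2}$, and call the results $J_{s+1},\ldots,J_{s+K}$. Then $\sum_a J_a J_a^* = 1$. Our first group of matrices consists of the $T_j^{1/2} J_a J_j^*$. We have
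\[\sum_a Q_j(T_j^{1/2} J_a J_j^*) = w_j T_j - J_j \Big ( \sum_a J_a^* \, T_j^{1/2} \, w_j \, T_j^{1/2} J_a \Big ) J_j^*.\]
In the last sum, the terms with $a > s$ act on orthogonal subspaces and contribute $O(K^{-1})$. Hence this sum equals $-\frac{1}{4} \, \phi(\zeta_j) + h_j$, where $h_j$ is Hermitian and $|h_j| \leq C\varepsilon_0$, with $C$ independent of $\varepsilon_0$. Summing over $j$, we obtain
\begin{equation} \label{rest}
f - \sum_{j,a} Q_j(T_j^{1/2} J_a J_j^*) \equiv \sum_{i=1}^s J_i \, \big ( \tfrac{1}{2} \, \phi(\zeta_i) + h_i \big ) \, J_i^*.
\end{equation}

The right hand side is therefore balanced. In view of (\ref{equil}), this means that the family $(\tr h_i)$ is orthogonal to the trivial flexes. Put $w_{ij} = w(\zeta_i - \zeta_j)$. We apply the dual of Proposition \ref{design} (iv) to the traces and (iii) to the traceless parts. This gives
\[h_i = \sum_{j \neq i} w_{ij} \, (t_{ij} + h_{ij}),\]
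where $t_{ij} = t_{ji} \in \R$ and $h_{ij}$ is traceless Hermitian. Both are linear in $(h_i)$ and of size $O(\varepsilon_0)$.

For each ordered pair $i \neq j$, let $c_{ij} = \frac{1}{4} + \frac{1}{2} \, t_{ij}$, and write $h_{ij}$ as in Lemma \ref{expander}, with matrices $X_l'$. Our second group consists of the eight maps $V_j \to V_i$ given by
\[(\tfrac{1}{8} \, c_{ij} + X_l')^{1/2}, \qquad U_l \, (\tfrac{1}{8} \, c_{ij} - X_l')^{1/2}.\]
They satisfy $\sum uu^* = c_{ij} + h_{ij}$ and $\sum u^*u = c_{ij}$. So they contribute $w_{ij} \, (c_{ij} + h_{ij})$ on $V_i$ and $w_{ji} \, c_{ij}$ on $V_j$. The sum over all ordered pairs is the right hand side of (\ref{rest}). \qed

Let $D$ be the covariant exterior derivative of $A_\Xi$. Let $R$ be large, and put $\ell = \log R$.

\begin{proposition} \label{local}
Suppose that $\dim V_0 \leq \varepsilon_0 n$ and $0 < \mu \leq C\ell^8$. Let $f$ be a Hermitian $\Lambda_+^2$-valued matrix function supported in $B_{2\ell}$, with $\|f\|_{\cC^\gamma} \leq C$. Assume that $\mu^{-1} \int f$ satisfies the hypotheses of Proposition \ref{matrix}. Then there are skew-Hermitian $1$-forms $b$ and $c$ such that
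\[P_+ Db = 0, \qquad i \, P_+(Dc + b \wedge b) = f + r,\]
where
\begin{align*}
\|c\|_{\cC^{1,\gamma}(B_1(x))} &\leq \ell^C \, R^2 \, (1 + |x|/R)^{-10}, \\
\|r\|_{\cC^\gamma(B_1(x))} &\leq \ell^C \, R^{-9} \, (1 + |x|/R)^{-10}.
\end{align*}
The diagonal entries of $b$ vanish. Moreover, $b$ is a sum of at most $C$ terms, each bounded together with two covariant derivatives by $\ell^C e^{-|x-y|^2/C}$ for some $y \in B_{\ell/4}$. The map $f \mapsto (b,c)$ is continuous from $\cC^{\gamma/2}$ to $\cC_{\mathrm{loc}}^{1,\gamma/2}$.
\end{proposition}

\textbf{Proof.}
On the matrix entry $(k,l)$, the connection is $d - \frac{i}{2} \, \eta(x,\cdot)$ with $\eta = \xi_k - \xi_l \in \Gamma$. It commutes with the translations $\varphi \mapsto e^{\frac{i}{2} \eta(y,x)} \, \varphi(x - y)$. On matrices, this phase factor is a unitary conjugation.

Let $\eta$ be as in (\ref{normal}). The function $G_\eta = \exp(-\frac{1}{4} \sum |\lambda_j| \, |z_j|^2)$ is annihilated by the covariant derivatives in the directions $z_1,\bar{z}_2,\bar{z}_3,\bar{z}_4$. Hence $D(G_\eta \, d\bar{z}_1)$ is a combination of the forms $dz_j \wedge d\bar{z}_1$, $j \geq 2$, and these lie in $\Lambda_-^2 \otimes \C$. Let $\pi_\eta$ be the orthogonal projection onto $\C \, d\bar{z}_1$, and let $e_1,\ldots,e_8$ be a real orthonormal basis. Then $\sum_a \pi_\eta e_a \wedge \overline{\pi_\eta e_a} = i \, dx_1 \wedge dy_1$. Thus, for a suitable smooth function $c_0 > 0$ on $\cN$, the forms $g_a(\eta,\cdot) = c_0(\eta) \, \psi(\eta) \, G_\eta \, \pi_\eta e_a$ satisfy
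\[P_+ Dg_a = 0, \qquad \sum_a \int P_+(g_a \wedge \bar{g}_a) = i \, w(\eta).\]
They extend smoothly by zero to all $\eta \in \Lambda_-^2$.

Apply Proposition \ref{matrix} to $\mu^{-1} \int f$. To each pair $(\nu,a)$ assign a point $y \in B_{\ell/4}$, in such a way that these points have mutual distances at least $\ell/C$. Define $\beta = \beta^{\nu,a}$ by
\[\beta_{kl}(x) = \mu^{1/2} \, e^{\frac{i}{2} \eta(y,x)} \, g_a(\eta,x - y) \, (u_\nu)_{kl}, \qquad \eta = \xi_k - \xi_l,\]
and let $b = \sum_{\nu,a} (\beta - \beta^*)$. Then $P_+ Db = 0$, and the bounds for $b$ follow from Lemma \ref{schur}.

Since $g_a(0,\cdot) = 0$ and $u_\nu$ vanishes on $V_{j_\nu}^\perp$, we have $\beta \wedge \beta = 0$. Moreover,
\[-i \sum_a \int P_+(\beta^* \wedge \beta) = -\mu \, u_\nu^* \, w_{j_\nu} u_\nu.\]
The matrix $-i \sum_a \int P_+(\beta \wedge \beta^*)$ arises from $\mu \, u_\nu u_\nu^*$ by a multiplier $h(\xi_k,\xi_l)$. This multiplier has derivatives of size $\ell^C$, and $h(\xi,\xi) = w(\xi - \zeta_{j_\nu})$. Products of terms with different centers contribute at most $\ell^C e^{-\ell^2/C}$. By Lemma \ref{schur}, the function $f' = f - iP_+(b \wedge b)$ therefore satisfies
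\begin{equation} \label{mean}
\int f' = (\text{a commutator of size } \ell^C) + O(R^{-2}).
\end{equation}
It is of size $\ell^C$ in $\cC^\gamma$ and has Gaussian decay outside $B_{2\ell}$.

Next consider $H = 4 \, P_+ DD^*$ on $\Lambda_+^2$-valued sections. The Weitzenb\"ock formula (cf.~\cite{Br}, Proposition 2.3) reads $H = \nabla^* \nabla + \rho(\eta)$ on each entry. Here $\rho(\eta)$ is, up to sign, twice the action of the curvature on $\Lambda_+^2$. Its eigenvalues are $0$ and $\pm 2(\lambda_1 + \lambda_j)$, $j = 2,3,4$. By Mehler's formula, the kernel of $e^{-tH}$ is $t^{-4} \, K(t\eta,x/\sqrt{t},y/\sqrt{t})$, where $K(\eta,x,y) = e^{\frac{i}{2} \eta(y,x)} \, k(\eta,x - y)$ and
\[k(\eta,z) = \prod_{j=1}^4 \frac{\lambda_j}{4\pi \sinh \lambda_j} \; \exp \Big ( -\frac{1}{4} \sum_{j=1}^4 \lambda_j \coth \lambda_j \, |z_j|^2 \Big ) \, e^{-\rho(\eta)}.\]
The function $k$ is smooth in $(\eta,z)$. For negative $\eta$ we have
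\[\sum_j |\lambda_j| - |\rho(\eta)| = 2 \, \min \{\lambda_2,\lambda_3,\lambda_4\} > 0.\]
Hence $k$ and its derivatives decay like $e^{-(|\eta| + |z|^2)/C}$ when $\eta$ lies in a closed cone in $\cN \cup \{0\}$. After multiplying by a cut-off function of $\eta$ which equals $1$ on $\Gamma$, we may assume that $k$ is a Schwartz function. We put
\[\varphi = \int_0^{R^2} e^{-tH} f' \, dt, \qquad c = -4i \, D^* \varphi, \qquad r = -e^{-R^2 H} f'.\]
Then $iP_+ Dc = H\varphi = f' + r$, which is the required equation.

We estimate $r$ by Lemma \ref{schur}. Replacing $K(R^2 \eta,x/R,y/R)$ by its value at $y = 0$ changes $r(x)$ by at most $\ell^C R^{-9} (1 + |x|/R)^{-10}$. What remains is the multiplier $-R^{-8} \, k(R^2 \eta,x/R)$ applied to $\int f'$. On a commutator we gain a factor $R^{-2}$, since $\eta_a \, k(R^2 \eta,\cdot)$ is $R^{-2}$ times a Schwartz function of $R^2 \eta$. By (\ref{mean}), this proves the pointwise bound for $r$. The covariant derivative of the kernel has the same form, with an additional factor $R^{-1}$, so the same argument bounds $\nabla r$.

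Lemma \ref{schur} also gives $|\varphi(x)| \leq \ell^C R^2 (1 + |x|/R)^{-10}$. The bound for $c$ now follows from Schauder estimates for $H\varphi = f' + r$. Each step depends continuously on $f$. \qed

\section{Construction of the approximate solutions}

We begin with a lemma on the torus $T = \R^8/\Z^8$. Let $\mathcal{L}$ be the lattice of constant integral $2$-forms. For each basis vector $dx_i \wedge dx_j$ we fix a line bundle with this Chern form. Taking tensor products, we obtain line bundles with connection $L_\lambda$, $\lambda \in \mathcal{L}$. Recall that the Chern character identifies $K(T)$ with the even integral cohomology. If $\epsilon = \pm dx_i \wedge dx_j$, then
\begin{equation} \label{split}
L_\epsilon \oplus L_{-\epsilon} \cong \C^2.
\end{equation}
Multiplying such relations, we see that each $L_\lambda$ has a complement in a trivial bundle which is a sum of bundles $L_{\lambda'}$. Since the $L_\lambda$ generate $K(T)$, every bundle becomes a sum of bundles $L_\lambda$ after adding a trivial bundle.

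\begin{lemma} \label{path}
Let $U \subset \mathcal{L} \otimes \R$ be a connected open set which contains $0$ and the rational points $\vartheta_1,\ldots,\vartheta_r$. Let $E'$ and $E''$ be Hermitian bundles with connection. Let $q$ be a large and sufficiently divisible integer. Suppose that $E_q$ is a direct sum of copies of $E'$ and $E''$ whose Chern character agrees in positive degrees with that of $\bigoplus L_{q^2 \vartheta_i}$.

Then, after adding trivial flat bundles, these two connections can be joined by a smooth path which consists of finitely many pieces. Each piece is constant near its ends and is isomorphic to a direct sum of paths $L_\lambda \otimes B_t$. Here $\lambda \in q^2 U$, and the path $B_t$ belongs to a finite list which is independent of $q$.
\end{lemma}

\textbf{Proof.}
Any relation in $K(T)$ gives a path: we add trivial bundles until the two sides are isomorphic, and then interpolate between the connections. We may tensor this path with $L_\lambda$ and apply it to a direct summand. We call this a move at $\lambda$. We have to show that finitely many relations suffice.

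Two relations turn $E_q$ into a sum of bundles $L_\lambda$ with $\lambda$ in a fixed finite set $\Sigma$. We enlarge $\Sigma$ so that it contains $0$ and generates the group $K(T)$. Let $\Sigma'$ consist of $\Sigma$ and its neighbors in $\mathcal{L}$. The relations supported in $\Sigma'$ form a finitely generated group $I$. If $\lambda$ and $\lambda'$ are neighbors, then every integer combination of line bundles supported in $\lambda' + \Sigma$ is congruent, modulo $L_\lambda \otimes I$, to one supported in $\lambda + \Sigma$.

Join each $\vartheta_i$ to $0$ by a fixed path in $U$, and approximate $q^2$ times this path by a lattice path. Moving along it, we replace $L_{q^2 \vartheta_i}$ by a combination supported in $\Sigma$. After balancing the ranks by trivial bundles, the remaining difference lies in $I$. Thus the formal difference of our two sums of line bundles is a signed sum of translates of generators of $I$. All points involved are within a bounded distance of the lattice paths, so they lie in $q^2 U$.

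These moves can be carried out in succession if we have enough spare copies of the finitely many line bundles involved. We create the spare copies beforehand from a large trivial bundle, using translates of (\ref{split}) along lattice paths. At the end we undo these preparatory moves. \qed

For an integer $m$ we use the metric $g_m = 2\pi m^2 g$. We transfer forms given in advance from $g$ to $g_m$ by the isometry which multiplies $k$-forms by $(2\pi m^2)^{k/2}$. Distances in the total space of $\Lambda^2 T^*M$ refer to a fixed metric.

\begin{proposition} \label{hprinciple}
Let $\cT \subset \Lambda^2 T^*M$ be a compact set with connected fibres such that $0 \in \cT_x = -\cT_x$. Let $\xi_1,\ldots,\xi_s$ be continuous sections of $\cT$ which occur in pairs $\pm \xi$. Suppose that $\sigma = -\frac{1}{s} \sum \xi_i^2$ is smooth and closed, with rational class. Let $\delta > 0$ and $\varrho \geq 1$. Then, for arbitrarily large $m$, there is an $SU(N)$-bundle $W$ with a connection $A$ such that the following holds on $(M,g_m)$.

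(i) Over each ball $B_\varrho(x)$ there is a unitary frame in which $\|A - A_\Theta\|_{\cC^4} \leq \delta$ in normal coordinates. Here $A_\Theta = -\frac{i}{2} \, \Theta(x,\cdot)$, and $\Theta$ is a constant diagonal matrix of $2$-forms whose entries are within $\delta$ of $\cT$. There are $s$ disjoint groups of at least $(1 - \delta) N/s$ entries, and those in the $i$-th group are within $\delta$ of $\xi_i(x)$.

(ii) The form $-\tr (iF_A)^2$ is a constant positive multiple of $\sigma$.
\end{proposition}

\textbf{Proof.}
In Steps 1--3 we prove the statement with (ii) replaced by
\begin{equation} \label{weak}
[-\tr (iF_A)^2] = \lambda \, [\sigma], \qquad |\lambda - 1| \leq \delta.
\end{equation}
The parameters are chosen in the order in which they appear. We fix a smooth finite-dimensional family of diffeomorphisms $\varphi_t$ such that $\varphi_0 = \id$ and $t \mapsto \varphi_t(x)$ is a submersion for all $x$. We only use small values of $t$.

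\emph{Step 1.} Let $p$ be a large integer. Take a smooth triangulation of $M$ and a fine standard subdivision of it. The Whitney form of the simplicial cocycle defined by $\sigma$ is uniformly close to $\sigma$ (see \cite{Dod}). Being closed, it has constant coefficients in the barycentric coordinates of each simplex. Adding a small coboundary, we make the cocycle rational. We obtain compatible constant rational forms $\sigma_\Delta$ on the simplices $\Delta$, which together represent $[\sigma]$.

On each $8$-simplex $\Delta$ we approximate the $\xi_i$ by constant rational forms, preserving the pairs, and list each of these $p$ times. The sum of their squares differs from $-ps \, \sigma_\Delta$ by a small rational $4$-form. We expand this form in a constant rational coframe which is comparable to an orthonormal one. Each of the $70$ monomials can be cancelled by a pair of small rational forms of the type $\pm(\kappa \, e^{12} + \kappa' e^{34})$. This gives a list of $r = ps + 140$ forms $\vartheta$, all close to $\cT_x$ for a fixed $x \in \Delta$, with
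\[\sum e^\vartheta = r - \tfrac{ps}{2} \, \sigma_\Delta + \nu_\Delta,\]
where $\nu_\Delta$ is a rational $8$-form.

\emph{Step 2.} Let $\mathcal{V}$ be the set of vertices. For each simplex $\Delta$, let $T_\Delta \subset (\R/\Z)^{\mathcal{V}}$ be the torus of points which are supported on the vertices of $\Delta$ and have coordinate sum zero. Let $X$ be the union of these tori. For an integer $k$, multiplying barycentric coordinates by $k$ gives a Lipschitz map $f_k: M \to X$.

We have $T_\Delta \cap T_{\Delta'} = T_{\Delta \cap \Delta'}$. Hence the $\sigma_\Delta$ and the $\nu_\Delta$ define classes $\sigma_X \in H^4(X,\Q)$ and $\nu_X \in H^8(X,\Q)$, and $f_k^* \sigma_X = k^4 \, [\sigma]$. The Chern character of the finite complex $X$ is a rational isomorphism. So there are an integer $d > 0$ and bundles $E'$, $E''$ whose Chern characters in positive degrees are $-\frac{dps}{2} \, \sigma_X$ and $d \, \nu_X$. We extend them to a neighborhood of $X$ and choose unitary connections.

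Let $E_q$ be the sum of $q^4$ copies of $E'$ and $q^8$ copies of $E''$. On each $8$-dimensional torus $T_\Delta$ we apply Lemma \ref{path} to our list, repeated $d$ times. For $U$ we take a small neighborhood of $\cT_x$. We may add the same trivial bundle to $E_q$ for all $\Delta$. The paths then end at $\bigoplus L_{q^2 \vartheta} \oplus \C^{r'}$, where $r'$ is independent of $\Delta$ but may be very large.

Choose an integer $J$ which is much larger than $r'$. By general position there are $\varphi_1,\ldots,\varphi_J$ in our family such that any nine of the preimages of the $7$-skeleton have empty intersection. The same holds for a thin neighborhood $G$ of the skeleton. Let $t: M \to [0,1]$ be a smooth function which vanishes near the skeleton and equals $1$ outside a compact subset of $G$.

Let $k$ be large and $m = qk$. In the interior of $\{t = 0\}$ we smooth $f_k$ near the skeleton, by mollifying at a small multiple of the scale $k^{-1}$. The new map stays in the neighborhood of $X$. Its $j$-th derivatives are bounded by $C_j k^j$, where $C_j$ is independent of $q$ once $k$ is large. We pull back the paths by $(t,f_k)$. Near the skeleton the result is the pull-back of $E_q$ plus a trivial bundle. So we obtain a smooth bundle with connection $W_1$ over $M$, and $\ch_2(W_1) = -\frac{dps}{2} \, m^4 \, [\sigma]$.

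On a ball of $g_m$-radius $2\varrho$, the bundle $W_1$ is a sum of pull-backs of bundles $L_\lambda \otimes B_t$. The first factor has curvature $iF = q^{-2} \lambda$ under our identification, and this is close to $\cT$. The second factor differs from a trivial connection by $O(q^{-1})$ in $\cC^4(g_m)$. Thus the first part of (i) holds for $W_1$ if $q$ is large.

\emph{Step 3.} We now remove most of the trivial summands. Let $\chi$ be a smooth function supported in the interior of $\{t = 1\}$ and equal to $1$ outside $G$. Choose linear maps $\iota_j: \C^{r'} \to \C^{8r'}$, $1 \leq j \leq J$, any eight of which form an isomorphism. Using the flat summand $\C^{r'}$ of $W_1$ over $\{t = 1\}$, we define a bundle map
\[\C^{Jr'} \to \bigoplus_j \varphi_j^* W_1 \oplus \C^{8r'}, \qquad (z_j) \mapsto \Big ( ((\chi \circ \varphi_j) \, z_j)_j, \, \sum_j \iota_j z_j \Big ).\]
It is injective, since at most eight of the functions $\chi \circ \varphi_j$ vanish at any point. Let $W_2$ be the orthogonal complement of its image, with the projected connection. Locally the image lies in a sum of trivial flat summands, and its derivatives with respect to $g_m$ are $O(m^{-1})$. Hence the first part of (i) holds for $W_2$.

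The rank of $W_2$ is $Jdr + 8r'$. On each ball, at least $(J - 8) \, dp$ entries are close to each $\xi_i$. Since $p$ and $J$ are large, the $SU$-bundle $W_3 = W_2 \oplus \overline{W}_2$ satisfies (i) and (\ref{weak}).

\emph{Step 4.} We apply Steps 1--3 with $2\varrho$ and a much smaller $\delta'$. By (i), the form $\sigma' = -\tr (iF)^2$ of $W_3$ is within $C\delta'$ of $\sigma$ in $\cC^0$. Averaging $\varphi_t^*$ against a smooth probability density is an operator with smooth kernel. We choose the density concentrated near $0$, and then $\delta'$ small. The average of $\sigma'$ is then as close to $\sigma$ in $\cC^8(g)$ as we wish. The same is true of a suitable finite arithmetic mean $\sigma''$ of forms $\varphi_t^* \sigma'$. This is the form $-\tr(iF)^2$ of a direct sum $W_4$ of bundles $\varphi_t^* W_3$, and $W_4$ satisfies (i) with $\delta/2$.

By Hodge theory, $\lambda \sigma - \sigma'' = d\beta$ with $\beta$ small in $\cC^7(g)$. Using the coordinate functions of an embedding of $M$, we write $\beta = \sum_l f_l \, dg_l \wedge du_l \wedge dv_l$. The functions $g_l,u_l,v_l$ are fixed, and the $f_l$ are small. Let $\kappa > 0$ be a small rational number, chosen before the density. The exact forms
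\[\vartheta_l = \kappa \, du_l \wedge dv_l - \frac{1}{4\kappa^2} \, df_l \wedge dg_l\]
are small in $\cC^6(g)$ and satisfy $2\kappa \sum \vartheta_l^2 = -d\beta$. We replace $W_4$ by a sum of copies, so that $\kappa$ times its rank is an integer. We then add this many trivial line bundles with $iF = \vartheta_l$, and as many with the conjugate connection, for each $l$. The resulting bundle $W$ satisfies (i) and (ii). \qed

We return to the data of Section 3, with $\sigma$ and $E$ as in Theorem \ref{main}. By (\ref{nec}), we can fix a unitary connection on $E$ with $P_+ \tr F = 0$.

\begin{corollary} \label{approx}
Let $\tau > 0$ be small, and put $\varrho = |\log \tau|$. There are $m \geq \tau^{-10}$ and an $SU$-bundle $W$ with a connection satisfying Proposition \ref{hprinciple} (ii) such that the following holds. Let $A$ be the connection on $W$ or on $W \oplus E$. Over each ball of $g_m$-radius $\varrho$ there are a unitary frame and a model $\Xi$ with $\dim V_0 \leq \tau n$ and
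\[\|A - A_\Xi\|_{\cC^4} \leq C\varrho \, \tau^2, \qquad \|P_+(iF_A) + \tau^2 \phi(\Xi)\|_{\cC^1} \leq \tau^3.\]
\end{corollary}

\textbf{Proof.}
Consider the differential of $(\xi_i) \mapsto \sum \xi_i^2$ at $(\zeta_i)$. By Lemma \ref{cone} it maps $(\Lambda_-^2)^s$ onto $\ker \Pi$, and by (\ref{Pi}) it maps $(\Lambda^2)^s$ onto $\Lambda^4$. By (\ref{equil}) we have $\sum \zeta_i \wedge \phi(\zeta_i) \in \ker \Pi$. So this form equals $\sum \zeta_i \wedge \zeta_i'$ for continuous sections $\zeta_i'$ of $\Lambda_-^2$. The implicit function theorem gives continuous sections
\[\xi_i = \zeta_i - \tau^2 \phi(\zeta_i) + \tau^2 \zeta_i' + O(\tau^4), \qquad \sum \xi_i^2 = \sum \zeta_i^2.\]
Working with one index from each pair, we keep the symmetry under $\pm$.

Let $\cT_x$ consist of the points $\xi - \tau^2 \phi_x(\xi)$, $\xi \in \cS_x$, and of the segments from $\zeta_i - \tau^2 \phi(\zeta_i)$ to $\xi_i$. For every $\vartheta \in \cT_x$ there is $\xi \in \cS_x$ with
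\[|\vartheta - \xi| \leq C\tau^2, \qquad |P_+ \vartheta + \tau^2 \phi_x(\xi)| \leq C\tau^4.\]
For $\vartheta = \xi_i$ we can take $\xi = \zeta_i$. Each $x_0$ has a neighborhood over which, in a local $Spin(7)$-frame, $\cT$ lies within $\tau^4$ of $\cT_{x_0}$ and the $\xi_i$ vary by less than $\tau^4$.

We apply Proposition \ref{hprinciple} with $\delta$ much smaller than $\tau^4$ and than the Lebesgue number of this cover. Replacing each entry of $\Theta$ by the corresponding point of $\cS_{x_0}$, we obtain $\Xi$. On each ball, the connection on $E$ is trivial up to $O(\varrho \, m^{-1})$, so $E$ contributes zero entries in $V_0$. Its rank is negligible if we replace $W$ by a sum of many copies. \qed

\section{The balancing condition}

From now on $A$ is one of the connections in Corollary \ref{approx}, and all norms refer to $g_m$. For a $3$-form $Y$ we write
\[\dv Y = \Pi \, dY.\]
Since $\Pi \sigma = 0$ and $E$ satisfies (\ref{nec}), we have $\Pi \tr (iF_A)^2 = 2 \dv Y_0$ with $\|Y_0\|_{\cC^2} = O(m^{-3})$. For a skew-Hermitian $1$-form $a$ of class $\cC^{1,\gamma}$, we define
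\begin{align*}
\mathbb{B}_a f &= \Pi \tr(iF_{A+a} \wedge f), \\
Y(a) &= Y_0 - \tr \big ( a \wedge F_A + \tfrac{1}{2} \, a \wedge D_A a + \tfrac{1}{3} \, a \wedge a \wedge a \big ).
\end{align*}
The Chern-Simons formula and (\ref{Pi}) give
\begin{equation} \label{balance}
\mathbb{B}_a \, P_+(iF_{A+a}) = \dv Y(a)
\end{equation}
in the sense of distributions. Thus seven components of the error are always a divergence. These are precisely the components which, apart from the trace, are excluded in Proposition \ref{matrix}. We will control them through $Y(a)$.

\begin{lemma} \label{inverse}
Consider the map $\mathbb{B}_0$ on traceless Hermitian $\Lambda_+^2$-valued endomorphisms, and the map $c \mapsto \tr(c \wedge iF_A)$ from traceless Hermitian $1$-forms to $3$-forms. They have pointwise right inverses $\mathbb{G}$ and $\mathbb{G}'$ which are bounded by $C$. The covariant derivatives of $\mathbb{G}$ and $\mathbb{G}'$ are $O(\tau)$ in $\cC^1$.
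\end{lemma}

\textbf{Proof.}
We have $[\Lambda_-^2,\Lambda_+^2] = \Lambda_+^2$ and $\Lambda^1 \wedge \Lambda_-^2 = \Lambda^3$. For the second identity, note that a $3$-form $\beta$ orthogonal to the left hand side satisfies $i_X \beta \in \Lambda_+^2$ for all $X$, while the non-zero elements of $\Lambda_+^2$ are non-degenerate.

Let $L$ be either map, and form $L^*$ with respect to the normalized trace. Then $L^*$ is linear in the traceless part of $F_A$, so it is bounded in the operator norm. Since the $\zeta_i$ span $\Lambda_-^2$ and have sum zero, $LL^*$ is uniformly positive. We take $L^*(LL^*)^{-1}$. The last claim holds because $\nabla F_A = O(\tau)$ in $\cC^1$. \qed

\begin{lemma} \label{regular}
Let $T \geq 1$, and suppose that $m/T$ is large. Consider $3$-forms $Z$ such that $Z$ and $\dv Z$ belong to $\cC^\gamma$. There is a linear operator $\mathbb{S}_T$ on these forms with $\dv \mathbb{S}_T Z = \dv Z$ and
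\[T^{-1} \, \|\mathbb{S}_T Z\|_{\cC^0} + \|\nabla \mathbb{S}_T Z\|_{\cC^\gamma} \leq C \, T^\gamma \, \big ( T^{-1} \, \|Z\|_{\cC^\gamma} + \|\dv Z\|_{\cC^\gamma} \big ).\]
The same estimate holds with $\gamma/2$ in place of $\gamma$.
\end{lemma}

\textbf{Proof.}
Passing to the metric $T^{-2} g_m$, we see that it suffices to treat $T = 1$ for a metric $\mu^2 g$ with $\mu$ large. The symbol of $\dv$ defines an isomorphism $\Lambda^3 \to TM \otimes \Lambda_+^2$. This is the transpose of the fact that $d\Omega$ determines $\nabla \Omega$ (see \cite{Fe}). We may therefore regard $Z$ as a $7$-form with values in $\Lambda_+^2$, and $\dv$ as the covariant exterior derivative of a fixed, not necessarily metric, connection. On unit balls and in a radial gauge, this connection is $d + B$ with $B = O(\mu^{-2})$ in $\cC^1$.

Let $\chi_p$ be a partition of unity subordinate to unit balls, with bounded overlap and bounded derivatives. Bogovski\u{\i}'s operator assigns to each $8$-form with compact support in a ball and integral zero a primitive with compact support in the ball. It is a pseudodifferential operator of order $-1$ (see \cite{CM}), so it maps $\cC^\gamma$ to $\cC^{1,\gamma}$. Let $Z_p$ be the primitive of $d(\chi_p Z)$ obtained in this way. Then $\sum Z_p$ satisfies the required estimate, and
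\[f = \dv \Big ( Z - \sum_p Z_p \Big ) = \sum_p B \wedge (\chi_p Z - Z_p)\]
is smaller by a factor $\mu^{-2}$ in $\cC^\gamma$. Since $f$ is a divergence, we can solve the elliptic equation $\dv \dv^* v = f$ on $M$. Schauder estimates for the metric $g$ give, after rescaling, $\|\dv^* v\|_{\cC^{1,\gamma}} \leq C\mu^{1+\gamma} \, \|f\|_{\cC^\gamma}$. We put $\mathbb{S}_1 Z = \sum Z_p + \dv^* v$. \qed

\section{The nonlinear problem}

We choose a small number $\varepsilon_1$, then a large number $R$, and then a small number $\tau$. Constants $C$ are independent of $R$ and $\tau$. The symbol $o(1)$ denotes terms which tend to zero uniformly as $\tau \to 0$ with $R$ fixed.

Let $\mathcal{B}$ be the set of pairs $(e,Y)$ such that $e$ is a traceless Hermitian $\Lambda_+^2$-valued endomorphism, $Y$ is a $3$-form, and
\[\mathbb{B}_0 e = 0, \qquad \|e\|_{\cC^\gamma} + \|Y\|_{\cC^{1,\gamma}} \leq \varepsilon_1.\]
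With the topology of $\cC^{\gamma/2} \times \cC^{1,\gamma/2}$, this is a compact convex set. We write $\hat{e} = e + \mathbb{G} \dv Y$, so that $\mathbb{B}_0 \hat{e} = \dv Y$.

\begin{proposition} \label{first}
For each $(e,Y) \in \mathcal{B}$ there is a traceless skew-Hermitian $1$-form $a_1 = \tau b + \tau^2 c$ such that
\[\|\tau^{-2} P_+(iF_{A+a_1}) - \hat{e}\|_{\cC^\gamma} \leq R^{-1/2}\]
and
\[\|b\|_{\cC^{1,\gamma}} + \|c\|_{\cC^{1,\gamma}} + \|\tau^{-2} \, Y(a_1)\|_{\cC^\gamma} \leq R^{11}.\]
It depends continuously on $(e,Y)$ in $\cC^{1,\gamma/2}$.
\end{proposition}

\textbf{Proof.}
Let $\{x_p\}$ be a maximal $\ell$-separated subset of $M$. Choose a partition of unity $\chi_p$ with bounded derivatives, such that $\chi_p$ is supported in $B_{2\ell}(x_p)$ and $\mu_p = \int \chi_p \geq \ell^8/C$. On $B_\varrho(x_p)$ we use normal coordinates, and we fix a frame and a model $\Xi_p$ as in Corollary \ref{approx}. Define
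\[f_p = \chi_p \, (\phi(\Xi_p) + e) + \mathbb{G} \dv (\chi_p Y).\]
Then $\sum f_p = \hat{e} - \tau^{-2} P_+(iF_A) + o(1)$ in $\cC^\gamma$, and
\[\Big | \mu_p^{-1} \int f_p - \phi(\Xi_p) \Big | \leq C\varepsilon_1.\]

We claim that $\int f_p$ is balanced up to $o(1)$. For the term $\phi(\Xi_p)$ this follows from (\ref{equil}) and $\dim V_0 \leq \tau n$. The other two terms are traceless. The map $\mathbb{B}_0$ sends their sum to $\dv (\chi_p Y)$, whose integral is $o(1)$, and $iF_A = \Xi_p + o(1)$. This proves the claim. We subtract from $f_p$ the product of $\chi_p$ and a constant matrix of size $o(1)$, depending linearly on $\int f_p$, so that the integral becomes exactly balanced. Here we use the identity matrix and the analogue of $\mathbb{G}$ for $\Xi_p$.

If $\varepsilon_1$ is small, Proposition \ref{local} applies and yields $b_p$, $c_p$, $r_p$. We cut off $b_p$ and $c_p$ between the radii $\varrho - 1$ and $\varrho$, and let $b$ and $c$ be the sums over $p$. Then
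\[\|b\|_{\cC^{1,\gamma}} \leq \ell^C, \qquad \|c\|_{\cC^{1,\gamma}} \leq \ell^C R^{10}.\]
We have
\[\tau^{-2} P_+(iF_{A+a_1}) = \tau^{-2} P_+(iF_A) + i\tau^{-1} P_+ D_A b + iP_+(D_A c + b \wedge b) + o(1).\]
The connection and the $Spin(7)$-structure differ from those of the model by $O(\varrho^C \tau^2)$. The cut-off changes $b_p$ by $O(e^{-\varrho^2/C})$. Hence $\tau^{-1} P_+ D_A b = o(1)$. At each point, at most $C\varrho^8$ of the forms $c_p$ are cut off, and each of them is $O(R^C \varrho^{-10})$ there. This error is $o(1)$ as well. The Gaussians belonging to different indices $p$ have centers at distance at least $\ell/2$, so the products $b_p \wedge b_{p'}$ with $p \neq p'$ contribute at most $\ell^C e^{-\ell^2/C}$. Finally, the sum of the $r_p$ is at most $\ell^C R^{-1}$. Altogether,
\[\|\tau^{-2} P_+(iF_{A+a_1}) - \hat{e}\|_{\cC^\gamma} \leq \ell^C R^{-1}.\]
Taking the trace shows that $P_+ d \tr c$ obeys the same bound. We may therefore replace $c$ by its traceless part.

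Since the diagonal entries of $b_p$ vanish, we have $\tr (b_p \wedge \Xi_p) = 0$. Hence $\tau^{-1} \tr (b \wedge F_A) = o(1)$, and the bound for $Y(a_1)$ follows. \qed

\begin{proposition} \label{second}
For each $(e,Y) \in \mathcal{B}$ there are a traceless skew-Hermitian $1$-form $a$ and a $3$-form $Y'$ such that $\|a\|_{\cC^{1,\gamma}} = o(1)$,
\[\tau^{-2} \dv Y(a) = \dv (Y + Y'),\]
and
\[\|\tau^{-2} P_+(iF_{A+a}) - \hat{e}\|_{\cC^\gamma} + \|Y'\|_{\cC^{1,\gamma}} \leq CR^{-1/3}.\]
Both depend continuously on $(e,Y)$ in $\cC^{1,\gamma/2}$.
\end{proposition}

\textbf{Proof.}
Let $Z = \tau^{-2} \, Y(a_1) - Y$. By Proposition \ref{first} and (\ref{balance}),
\[\|Z\|_{\cC^\gamma} \leq 2R^{11}, \qquad \|\dv Z\|_{\cC^\gamma} \leq CR^{-1/2}.\]
Put $T = R^{12}$ and $Z' = \mathbb{S}_T Z$. Since $12\gamma - \frac{1}{2} < -\frac{1}{3}$, Lemma \ref{regular} gives
\[\|Z'\|_{\cC^0} \leq CR^{12}, \qquad \|\nabla Z'\|_{\cC^\gamma} \leq CR^{-1/3}.\]
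We define
\[a = a_1 + i\tau^2 \, \mathbb{G}' Z'.\]
By Lemma \ref{inverse}, we have $\|D_A(\mathbb{G}' Z')\|_{\cC^\gamma} \leq CR^{-1/3} + o(1)$. This proves the estimate for the curvature. Moreover, the definition of $\mathbb{G}'$ gives
\[\tau^{-2} \, Y(a) = Y + Z - Z' + Z'', \qquad \|Z''\|_{\cC^\gamma} = o(1).\]
As $\dv Z = \dv Z'$, the identity (\ref{balance}) implies
\[\dv Z'' = \tau^{-2} \, \mathbb{B}_a \, P_+(iF_{A+a}) - \mathbb{B}_0 \hat{e}.\]
The right hand side is at most $CR^{-1/3}$ in $\cC^\gamma$. So $Y' = \mathbb{S}_1 Z''$ has the required properties. \qed

\textbf{Proof of Theorem \ref{main}.}
For $(e,Y) \in \mathcal{B}$, let $a$ and $Y'$ be as in Proposition \ref{second}, and put
\[e' = \tau^{-2} \, (1 - \mathbb{G} \mathbb{B}_0) \, P_+(iF_{A+a}) - e.\]
Then $e'$ is traceless, $\mathbb{B}_0 e' = 0$, and $\|e'\|_{\cC^\gamma} \leq CR^{-1/3}$. If $R$ is large, $(e,Y) \mapsto (-e',-Y')$ is a continuous map of $\mathcal{B}$ into itself. By Schauder's theorem it has a fixed point.

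At the fixed point we have $e + e' = 0$, so that $P_+(iF_{A+a}) = \mathbb{G} v$ for a section $v$ of $\Lambda_+^2$. We also have $Y + Y' = 0$, so that $\mathbb{B}_a \mathbb{G} v = 0$ by (\ref{balance}). Since $\mathbb{B}_a \mathbb{G} = 1 + o(1)$, it follows that $v = 0$. Thus
\[P_+ F_{A+a} = 0.\]
In local Coulomb gauges this equation is elliptic. Hence $A + a$ is gauge equivalent to a smooth connection.

This argument applies both to $W$ and to $W \oplus E$. On $W$ the structure group remains special unitary, because $a$ is traceless. By Proposition \ref{hprinciple} (ii), the class $c_2(W)$ is a positive multiple of $[\sigma]$. Finally, every element of $K(M)$ is the difference of a bundle and a trivial bundle. This gives the last statement of the theorem. \qed

\section{Discussion}

We now suppose that $\Omega$ is parallel. Then $P_+$ and $\Pi$ map harmonic forms to harmonic forms (see \cite{Jo}).

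\textbf{Proof of Theorem \ref{spin7}.}
If the holonomy group equals $Spin(7)$, then $\Lambda_+^2$ has no non-zero harmonic section (see \cite{Jo}, Section 10.6). So all harmonic $2$-forms lie in $\Lambda_-^2$, and all harmonic $4$-forms lie in $\ker \Pi$. In particular, every bundle satisfies (\ref{nec}). By Lemma \ref{cone}, the harmonic representative of a class close to $[\Omega]$ is positive. Hence Theorem \ref{main} applies. Every instanton is a direct sum of irreducible ones, so these generate $K(M)$. \qed

\textbf{Proof of Theorem \ref{cy}.}
We first describe $\cK$ near $\omega^2$. We have $\Lambda_-^2 = \mathfrak{su}(4) \oplus \mathfrak{m}$, where $\mathfrak{su}(4)$ consists of the primitive $(1,1)$-forms and $\mathfrak{m}$ is a $6$-dimensional space of forms of type $(2,0) + (0,2)$.

The products $\mathfrak{su}(4) \wedge \mathfrak{su}(4)$ span the $36$-dimensional space of real $(2,2)$-forms. To see this, let $l$ be a functional which annihilates them. On $(1,1)$-forms we then have $l(\xi^2) = \langle \xi,\omega \rangle \, l'(\xi)$ with $l'$ linear. The forms of rank one have square zero, so $l'$ vanishes on them. Hence $l' = 0$.

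The negative forms are a non-empty open subset of $\mathfrak{su}(4)$. For each of them, the average of $-\xi^2$ over $SU(4)$ is a positive multiple of $\omega^2$. As in Lemma \ref{cone}, we conclude that
\begin{equation} \label{face}
\text{$\cK$ contains all real $(2,2)$-forms close to $\omega^2$.}
\end{equation}

The span of $\mathfrak{su}(4) \wedge \mathfrak{m}$ consists of forms of type $(3,1) + (1,3)$. Wedging $dz_1 \wedge dz_2$ with a diagonal element of $\mathfrak{su}(4)$ gives a primitive part proportional to $\lambda_3 - \lambda_4$ and a trace part proportional to $\lambda_3 + \lambda_4$. So the span contains the irreducible $20$-dimensional space of primitive forms and a $6$-dimensional summand. Since $36 + 26 = \dim \ker \Pi - 1$, the span of $\mathfrak{su}(4) \wedge \Lambda_-^2$ is the orthogonal complement of $\Re \theta$ in $\ker \Pi$.

Let $l \neq 0$ be a functional on $\ker \Pi$ which is non-negative on $\cK$ and vanishes at $\omega^2$. By averaging, the quadratic form $l(-\xi^2)$ vanishes at all negative $\xi \in \mathfrak{su}(4)$. These points are local minima in $\Lambda_-^2$. Hence $l$ annihilates $\mathfrak{su}(4) \wedge \Lambda_-^2$. Since $l(\Omega) > 0$, the functional $l$ is a positive multiple of $\langle \cdot,\Re \theta \rangle$. By separation of convex sets, we obtain the following: if $\alpha \in \ker \Pi$ and $\langle \alpha,\Re \theta \rangle > 0$, then $\alpha + t\omega^2$ is positive for all large $t$.

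Now let $\alpha$ and $h$ denote the harmonic representatives of the given classes. Since $h^{2,0}(M) = 0$, the form $h$ has type $(1,1)$, and $\Pi \alpha$ is a constant multiple of $\omega$. The rotation generated by $\omega$ changes $\Omega$ by a multiple of $\Im \theta$. So this constant is proportional to $\int_M \alpha \wedge \Im \theta = 0$. The $(4,0)$-part of $\alpha$ is a constant multiple of $\theta$, and hence $\langle \alpha,\Re \theta \rangle$ is a positive constant. We write
\[\alpha + nh^2 = \big ( \alpha + \tfrac{n}{2} \, \omega^2 \big ) + n \, \big ( h^2 - \tfrac{1}{2} \, \omega^2 \big ).\]
By compactness of $M$, the first term is positive for large $n$. The second lies in $\cK$ by (\ref{face}). We conclude by applying Theorem \ref{main} to $\sigma = \alpha + nh^2$. \qed

We close with the limits of the method. It gives no useful bound for the rank of $W$ or for the multiple of $[\sigma]$, and it says nothing about a fixed structure group such as $SU(2)$. The second Chern form of an arbitrary $SU(N)$-instanton lies in the cone generated by $-\xi^2$ for all $\xi \in \Lambda_-^2$, whereas we use only negative $\xi$. Finally, a form of type $(2,2)$ on a Calabi-Yau fourfold is never positive in our sense. The case $\int_M \alpha \wedge \theta = 0$, which is the one related to the Hodge conjecture, is therefore not covered.

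\begin{thebibliography}{99}
\bibitem{AR}
L. Asimow and B. Roth, \textit{The rigidity of graphs,} Trans. Amer. Math. Soc. 245, 279-289 (1978)

\bibitem{Br}
S. Brendle, \textit{Complex anti-self-dual instantons and Cayley submanifolds,} preprint (2003)

\bibitem{CM}
M. Costabel and A. McIntosh, \textit{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains,} Math. Z. 265, 297-320 (2010)

\bibitem{Dod}
J. Dodziuk, \textit{Finite-difference approach to the Hodge theory of harmonic forms,} Amer. J. Math. 98, 79-104 (1976)

\bibitem{Do1}
S. K. Donaldson, \textit{The approximation of instantons,} Geom. Funct. Anal. 3, 179-200 (1993)

\bibitem{Do2}
S. K. Donaldson, \textit{Symplectic submanifolds and almost-complex geometry,} J. Diff. Geom. 44, 666-705 (1996)

\bibitem{DT}
S. K. Donaldson and R. P. Thomas, \textit{Gauge theory in higher dimensions,} The geometric universe (Oxford 1996), 31-47, Oxford University Press (1998)

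\bibitem{Fe}
M. Fern\'andez, \textit{A classification of Riemannian manifolds with structure group $Spin(7)$,} Ann. Mat. Pura Appl. 143, 101-122 (1986)

\bibitem{GPTW}
M. Galdeano, D. Platt, Y. Tanaka, and L. Wang, \textit{$Spin(7)$-instantons on Joyce's first examples of compact $Spin(7)$-manifolds,} arXiv:2310.03451 (2023)

\bibitem{GGP}
M. Garc\'{\i}a P\'erez, A. Gonz\'alez-Arroyo, and C. Pena, \textit{Perturbative construction of self-dual configurations on the torus,} J. High Energy Phys. 09, 033 (2000)

\bibitem{Ha}
M. B. Hastings, \textit{Random unitaries give quantum expanders,} Phys. Rev. A 76, 032315 (2007)

\bibitem{Jo}
D. Joyce, \textit{Compact Manifolds with Special Holonomy,} Oxford University Press (2000)

\bibitem{Le}
C. Lewis, \textit{$Spin(7)$ instantons,} D.Phil. thesis, Oxford (1998)

\bibitem{Ra}
T. R. Ramadas, \textit{$Spin(7)$ instantons and the Hodge conjecture for certain abelian four-folds: a modest proposal,} arXiv:0809.3927 (2008)

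\bibitem{Ri}
\'E. Ricard, \textit{H\"older estimates for the noncommutative Mazur maps,} Arch. Math. 104, 37-45 (2015)

\bibitem{Tan}
Y. Tanaka, \textit{A construction of $Spin(7)$-instantons,} Ann. Global Anal. Geom. 42, 495-521 (2012)

\bibitem{Ta1}
C. H. Taubes, \textit{Self-dual Yang-Mills connections on non-self-dual $4$-manifolds,} J. Diff. Geom. 17, 139-170 (1982)

\bibitem{Ta2}
C. H. Taubes, \textit{Self-dual connections on $4$-manifolds with indefinite intersection matrix,} J. Diff. Geom. 19, 517-560 (1984)

\bibitem{Ti}
G. Tian, \textit{Gauge theory and calibrated geometry, I,} Ann. of Math. 151, 193-268 (2000)

\bibitem{Tr}
T. Tran, \textit{Quantum expanders and dimension-free commutator bounds,} arXiv:2609.20161 (2026)

\bibitem{Wa}
T. Walpuski, \textit{$Spin(7)$-instantons, Cayley submanifolds and Fueter sections,} Comm. Math. Phys. 352, 1-36 (2017)
\end{thebibliography}
\end{document}
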